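\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools}

\theoremstyle{plain}
\newtheorem{outtheorem}{Theorem}
\renewcommand{\theouttheorem}{\Alph{outtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sg}{\mathfrak{s}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\ngo}{\mathfrak{n}}
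\newcommand{\Mo}{\mathrm{M}}
\newcommand{\Hm}{\mathrm{H}}
\newcommand{\Bk}{\mathrm{B}}
\newcommand{\oa}{\mathsf{a}}
\newcommand{\ob}{\mathsf{b}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Linear and dynamical stability of homogeneous expanding Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every homogeneous expanding Ricci soliton, and in particular every homogeneous Einstein manifold of negative scalar curvature, is linearly stable, thereby confirming a conjecture of Jablonski, Petersen and Williams. The stability is strict except for the hyperbolic plane, with a spectral gap that grows linearly in the dimension. As an application, we prove that these solitons, and more generally all left-invariant Ricci flows on simply connected completely solvable Lie groups, are dynamically stable under inhomogeneous perturbations in dimension at least three.
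\end{abstract}

\maketitle

\section{Introduction}

A family of Riemannian metrics $g(t)$ on a manifold $M^m$ is a \emph{Ricci flow} if
\begin{equation}\label{eq:RF}
\frac{\partial g(t)}{\partial t}=-2\ric(g(t)).
\end{equation}
It is \emph{immortal} if it exists for all positive times, and \emph{homogeneous} if every $g(t)$ has a transitive isometry group. For homogeneous metrics \eqref{eq:RF} is an ordinary differential equation, and the study of its long-time behavior has been guided by two questions: which solutions are immortal, and what do they converge to?

By work of Lafuente \cite{Laf} and B\'erard-Bergery \cite{BB}, every homogeneous Ricci flow on $\R^m$ is immortal. The \emph{dynamical Alekseevskii conjecture} is the converse statement up to coverings; see \cite{Boe}, \cite{Ara}, \cite{Bil} and the references therein. As for the second question, B\"ohm and Lafuente have shown in \cite{BL18} that the blow-downs of an immortal homogeneous solution subconverge to a homogeneous \emph{expanding Ricci soliton}, that is, to a metric with
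\begin{equation}\label{eq:soliton}
\ric(g)=\lambda g+\tfrac12\mathcal L_Xg,\qquad \lambda<0,
\end{equation}
for some vector field $X$. Their proof of the Alekseevskii conjecture \cite{BL23} implies that every such space is a \emph{solvsoliton} in the sense of Lauret \cite{Lau11}. Solvsolitons include the symmetric spaces of noncompact type, but they also occur in continuous families, and a classification seems out of reach.

These results describe the Ricci flow on a finite-dimensional set of metrics. For solvsolitons to be models for the long-time behavior of \eqref{eq:RF} itself, they must also attract metrics without symmetry. A solution of \eqref{eq:soliton} is a fixed point of $\partial_tg=-2\ric(g)+2\lambda g+\mathcal L_Xg$, and the linearization of this flow in DeTurck's gauge is
\[
Lh=\Delta_Lh+2\lambda h+\mathcal L_Xh,
\]
where $\Delta_L$ is the Lichnerowicz Laplacian. The soliton is \emph{linearly stable} if $(Lh,h)_{L^2}\le0$ for all compactly supported symmetric $2$-tensors $h$. It is \emph{strictly} linearly stable if $(Lh,h)_{L^2}\le-\epsilon\|h\|^2_{L^2}$ for some $\epsilon>0$.

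Einstein metrics of nonpositive sectional curvature are linearly stable by the Bochner formula of Koiso \cite{Koi}. The first non-Einstein solvsolitons, in dimensions three and four, were treated by Guenther, Isenberg and Knopf \cite{GIK}. Jablonski, Petersen and Williams \cite{JPW1} then proved linear stability for many more examples, among them the two-step nilsolitons, the nilsolitons of dimension at most six, and the Einstein solvmanifolds of dimension at most seven with nilradical of codimension one. They conjectured that \emph{every solvsoliton is linearly stable}, and showed in \cite{JPW2} that this holds after taking the product with a Gaussian soliton of large enough dimension.

In this article, we confirm their conjecture. Set
\[
\kappa_m\coloneqq\max\Big\{\frac1{20},\ \frac m8-\frac{11}{12}\Big\}.
\]

\begin{outtheorem}\label{thm:A}
Every homogeneous expanding Ricci soliton $(M^m,g)$ is linearly stable. Moreover, unless it is a hyperbolic plane,
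\[
(Lh,h)_{L^2}\le-\kappa_m|\lambda|\,\|h\|_{L^2}^2
\]
for all compactly supported symmetric $2$-tensors $h$.
\end{outtheorem}

The hyperbolic plane is not strictly stable, and the coefficient $\frac18$ is optimal (see Remark \ref{rem:sharp}). Theorem \ref{thm:A} covers all homogeneous Einstein manifolds of negative scalar curvature, many of which have sectional curvatures of both signs.

The proof has two ingredients. The first is an identity, valid on every Lie group with a left-invariant metric, which writes the quadratic form of $L$ as a sum of two squares and an algebraic term (Proposition \ref{prop:squares}). One square is a modification of the exterior derivative of $h$, viewed as a $1$-form with values in the flat bundle of right-invariant vector fields. Flat bundles of Killing fields are a classical tool on symmetric spaces \cite{MM}, and the gain coming from non-unimodularity is in the spirit of \cite{DX}. The point of our identity is that the curvature tensor cancels out. What is left is a positive term of order $m$ and an error that depends only on the size of the operators $\ad u$.

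The second ingredient is a sharp bound for these operators which does not depend on the dimension (Proposition \ref{prop:schwarz}). It follows from a second sum of squares, which uses both the Jacobi identity and the soliton equation. As a by-product, the sectional curvature of any homogeneous expanding soliton satisfies $|\sec|\le6|\lambda|$, and the eigenvalues of any nilsoliton derivation are less than $2|\lambda|$.

Our lower bound for $-L$ depends continuously on the Lie bracket. We can therefore use it along homogeneous solutions that are only asymptotically self-similar. Recall that a solvable Lie group is \emph{completely solvable} if all operators $\ad u$ have real eigenvalues. Every homogeneous expanding soliton is isometric to such a group.

\begin{outtheorem}\label{thm:B}
Let $\bar g(t)$, $t\ge0$, be a Ricci flow of left-invariant metrics on a simply connected, completely solvable Lie group of dimension $m\ge3$. For every $K>0$ there is $\epsilon>0$ with the following property. Let $k_0$ be a symmetric $2$-tensor whose covariant derivatives of all orders are bounded, and suppose that, with respect to $\bar g(0)$,
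\[
\|k_0\|_{L^2}\le K,\qquad\|k_0\|_{L^\infty}\le\epsilon .
\]
Then the Ricci flow $g(t)$ with $g(0)=\bar g(0)+k_0$ is immortal, and there are diffeomorphisms $\Phi_t$ such that for all $l\ge0$ and $t\ge1$,
\[
\sup\big|\nabla^l\big(\Phi_t^*g(t)-\bar g(t)\big)\big|_{\bar g(t)}\le C_l\,t^{-\frac l2-\frac{\kappa_m}4}.
\]
In particular, every homogeneous expanding Ricci soliton of dimension at least three is dynamically stable.
\end{outtheorem}

Dynamical stability was known for Euclidean and hyperbolic space \cite{SSS08,SSS11}, for symmetric spaces of noncompact type, where Bamler \cite{Bam} allows much weaker decay, and in weighted H\"older spaces for those solvsolitons that were known to be strictly linearly stable \cite{WW}. Once the linear estimate is available, our proof follows the energy method of Schn\"urer, Schulze and Simon \cite{SSS11}.

The article is organized as follows. Section \ref{sec:prelim} recalls the structure of solvsolitons and the linearized flow. In Section \ref{sec:squares} we prove the identity for left-invariant metrics, and in Section \ref{sec:bounds} we establish the algebraic bounds. Theorem \ref{thm:A} is proved in Section \ref{sec:main}, and Theorem \ref{thm:B} in Section \ref{sec:dynamics}.

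\section{Preliminaries on homogeneous expanding solitons}\label{sec:prelim}

Let $\sg$ be a Lie algebra with bracket $\mu=[\cdot,\cdot]$, an inner product and an orthonormal basis $\{e_i\}$. We write
\[
c_{ijk}=\la[e_i,e_j],e_k\ra,\qquad A_i=\ad e_i .
\]
The squared norm of a tensor is the sum of the squares of all its components; thus $|\mu|^2=\sum c_{ijk}^2$, and $|E|^2=\tr EE^t$ for an endomorphism $E$. Let $\Bk$ be the Killing form and let $\Hm$ be the mean curvature vector, $\la\Hm,u\ra=\tr\ad u$. Define symmetric operators $\oa_\sg$, $\ob_\sg$ and $\Mo_\sg$ by
\[
\la\oa_\sg u,u\ra=|\ad u|^2,\qquad\la\ob_\sg u,u\ra=\frac12\sum_{i,j}\la[e_i,e_j],u\ra^2,\qquad\Mo_\sg=\frac12(\ob_\sg-\oa_\sg).
\]
Let $\pi(E)\mu=E\mu(\cdot,\cdot)-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$, which vanishes precisely when $E$ is a derivation. Then $\pi$ is a representation of $\mathfrak{gl}(\sg)$ with $\pi(E)^t=\pi(E^t)$, and
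\begin{equation}\label{eq:moment}
\la\pi(E)\mu,\mu\ra=4\tr(\Mo_\sg E).
\end{equation}
For the associated left-invariant metric we have \cite[7.38, 7.39]{Bes}
\begin{equation}\label{eq:scal}
\scal=-\frac14|\mu|^2-\frac12\sum_i\Bk(e_i,e_i)-|\Hm|^2,
\end{equation}
and $\Ric=\Mo_\sg$ when $\sg$ is nilpotent.

\begin{definition}[Normalized solvsoliton algebra]\label{def:norm}
A metric Lie algebra $\sg$ is a \emph{normalized solvsoliton algebra} if it is an orthogonal sum $\sg=\ag\oplus\ngo$ such that
\begin{enumerate}
\item $\ngo$ is a nilpotent ideal with $\Mo_\ngo=-\Id+D$, where $D$ is a positive definite symmetric derivation of $\ngo$;
\item $\ag$ is an abelian subalgebra which acts on $\ngo$ by symmetric derivations commuting with $D$, and $\la Z,Z'\ra=\tr(\ad Z\ad Z')$ for $Z,Z'\in\ag$.
\end{enumerate}
\end{definition}

Such an algebra is completely solvable. We rely on the following structure theorem.

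\begin{theorem}[\cite{BL23}, \cite{Jab}, \cite{Lau11}]\label{thm:structure}
A homogeneous expanding Ricci soliton with $\lambda=-1$ is isometric to a simply connected Lie group whose metric Lie algebra is a normalized solvsoliton algebra.
\end{theorem}

Here \cite{BL23} and \cite{Jab} show that the space is a simply connected solvsoliton. The description of its Lie algebra, after the isometric modification that replaces each $\ad Z$ by its symmetric part, is in \cite[Section 4]{Lau11}; it extends Heber's results \cite{Heb} in the Einstein case. Flat space corresponds to $\ag=0$ and $D=\Id$.

\begin{notation}\label{not:basis}
For a normalized solvsoliton algebra we set
\[
n=\dim\ngo,\qquad r=\dim\ag,\qquad m=n+r,\qquad T=\tr D .
\]
We regard $\ag$ as a commuting space of symmetric operators on $\ngo$, so $r\le n$. The operator $\oa_\ngo$ commutes with every symmetric derivation $E$ of $\ngo$, because $\ad(Eu)=[E,\ad u]$ and $[E,\cdot]$ is self-adjoint. Also $\ob_\ngo=\oa_\ngo+2(D-\Id)$. Hence $\ngo$ has an orthonormal basis $\mathcal X$ whose elements $x$ satisfy
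\[
Dx=d_xx,\qquad\oa_\ngo x=a_xx,\qquad\ob_\ngo x=b_xx,\qquad[Z,x]=\la\rho_x,Z\ra x\quad(Z\in\ag)
\]
for some $\rho_x\in\ag$. We put $w_x=|\rho_x|^2$ and $A_x=\ad x$, acting on $\sg$. We complete $\mathcal X$ to a basis $\{e_i\}$ of $\sg$ with an orthonormal basis $\{Z_p\}$ of $\ag$. Then
\begin{equation}\label{eq:basic}
b_x-a_x=2(d_x-1),\qquad\sum_xw_x=r .
\end{equation}
The operators $\oa_\sg$, $\ob_\sg$ and $\Mo_\sg$ are diagonal in this basis. Their eigenvalues are $a_x+w_x$, $b_x+w_x$ and $d_x-1$ on $x$, and $1$, $0$ and $-\frac12$ on $\ag$. The Killing form agrees with the inner product on $\ag$ and has kernel $\ngo$.
\end{notation}

By \eqref{eq:moment}, $\tr DE=\tr E$ for every derivation $E$ of $\ngo$. Hence $\tr D^2=T$, and $\Hm$ is the orthogonal projection of $D$ to $\ag$. Taking the trace of $\Mo_\ngo$ and using \eqref{eq:scal}, we obtain
\begin{equation}\label{eq:traces}
|\Hm|^2\le T,\qquad\sum_xa_x=|\mu_\ngo|^2=4(n-T),\qquad\scal+m=T-|\Hm|^2 .
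\end{equation}

\subsection{The linearized flow}
We identify symmetric $2$-tensors with symmetric endomorphisms, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2$. Our conventions are $\Delta_Lh=\Delta h+2\mathring Rh-\Ric h-h\Ric$ and
\[
\la\mathring Rh,h\ra=\sum_{i\ne j}\sec(e_i,e_j)\,h_ih_j
\]
in an orthonormal basis with $he_i=h_ie_i$. Set
\[
Q(h)\coloneqq\int_M|\nabla h|^2-2\la\mathring Rh,h\ra .
\]
If \eqref{eq:soliton} holds with $\lambda=-1$, then the symmetric part of $\nabla X$ is $\Ric+\Id$. So $\dv X=\scal+m$, and
\[
(\mathcal L_Xh,h)=\int_M-\tfrac12(\dv X)|h|^2+2\la(\Ric+\Id)h,h\ra .
\]
On a homogeneous soliton we therefore have, as in \cite{JPW1},
\begin{equation}\label{eq:LQ}
-(Lh,h)=Q(h)+\tfrac12(\scal+m)\|h\|^2 .
\end{equation}

\section{A sum of squares for left-invariant metrics}\label{sec:squares}

In this section $S$ is any Lie group with a left-invariant metric, and $\sg$ is its Lie algebra. In the left-invariant frame $\{e_i\}$ a symmetric $2$-tensor is a function $h=(h_{jk})$ with values in the symmetric matrices. We have $\nabla_{e_i}h=e_i(h)+[\Gamma_i,h]$, where $\Gamma_i$ is the skew-symmetric matrix given by
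\[
\la\Gamma_ie_j,e_k\ra=\Gamma_{ijk}=\tfrac12(c_{ijk}-c_{ikj}-c_{jki}).
\]
To a symmetric endomorphism $h$ of $\sg$ we associate the tensors
\[
P_{ijk}=\la[he_i,e_j],e_k\ra,\qquad O_{ijk}=\la h[e_i,e_j],e_k\ra,\qquad v_k=\tr(A_kh),
\]
\[
\Pi_{ijk}=P_{ijk}-P_{jik}-O_{ijk},\qquad\Lambda_{ijk}=\tfrac12(P_{ikj}-P_{jki}),\qquad\Psi=\Pi+\Lambda .
\]
The tensors $\Pi=-\pi(h)\mu$, $\Lambda$ and $\Psi$ are skew in the first two indices. The error term in our identity is the nonnegative quadratic form
\begin{equation}\label{eq:E}
\E(h)\coloneqq\frac12\sum_k\big|A_kh-hA_k^t\big|^2+\sum_k\big(\tr A_kh\big)^2 .
\end{equation}
Since $P_{ikj}=-\la A_khe_i,e_j\ra$, we have $\E(h)=2|\Lambda|^2+|v|^2$.

We begin with the terms of order zero. Formula \eqref{eq:order0} below is a version of the formula for the Lichnerowicz Laplacian of an invariant tensor; compare \cite{LW}.

\begin{lemma}\label{lem:order0}
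For every symmetric endomorphism $h$ of $\sg$,
\[
\sum_i\big|[\Gamma_i,h]\big|^2-2\la\mathring Rh,h\ra=\frac12|\Psi|^2+\frac94|v|^2-\frac14\E(h).
\]
\end{lemma}

\begin{proof}
Both sides are independent of the orthonormal basis, so we may assume that $he_i=h_ie_i$. For a function $f$ of $(i,j,k)$, write
\[
\mathsf S[f]=\sum f\,c_{ijk}^2,\qquad\mathsf C[f]=\sum f\,c_{ijk}c_{ikj}.
\]
The first sum is unchanged if $i$ and $j$ are interchanged in $f$, and the second if $j$ and $k$ are. Expanding $\sum_i|[\Gamma_i,h]|^2=\sum\Gamma_{ijk}^2(h_j-h_k)^2$ and renaming indices gives
\[
\sum_i\big|[\Gamma_i,h]\big|^2=\mathsf S\big[\tfrac12(h_j-h_k)^2+\tfrac14(h_i-h_j)^2\big]+\mathsf C\big[(h_i-h_j)^2-\tfrac12(h_j-h_k)^2\big].
\]
By \cite[7.30]{Bes}, for orthonormal $y,z\in\sg$,
\begin{equation}\label{eq:sec}
\sec(y,z)=-\tfrac34|[y,z]|^2-\tfrac12\la[y,[y,z]],z\ra-\tfrac12\la[z,[z,y]],y\ra+|U(y,z)|^2-\la U(y,y),U(z,z)\ra,
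\end{equation}
where $2\la U(y,z),u\ra=\la[u,y],z\ra+\la[u,z],y\ra$. The right-hand side vanishes for $y=z$, and $\sum_ih_iU(e_i,e_i)=v$. Hence
\[
\la\mathring Rh,h\ra=\mathsf S\big[\tfrac12h_jh_k-\tfrac34h_ih_j\big]+\mathsf C\big[\tfrac12h_jh_k-h_ih_j\big]-|v|^2 .
\]
Combining the two formulas and using the symmetries of $\mathsf S$ and $\mathsf C$, we get
\begin{equation}\label{eq:order0}
\sum_i\big|[\Gamma_i,h]\big|^2-2\la\mathring Rh,h\ra=\tfrac12\,\mathsf S\big[(h_i+h_j-h_k)^2\big]+\mathsf C[h_i^2]+2|v|^2 .
\end{equation}
Now $\Pi_{ijk}=(h_i+h_j-h_k)c_{ijk}$, so the first term is $\frac12|\Pi|^2$. Moreover,
\[
\la\Pi,\Lambda\ra=\sum\Pi_{ijk}P_{ikj}=\mathsf C\big[h_i(h_i+h_j-h_k)\big]=\mathsf C[h_i^2].
\]
Thus \eqref{eq:order0} equals $\frac12|\Psi|^2-\frac12|\Lambda|^2+2|v|^2$, which is the claim.
\end{proof}

Since $\dv e_i=-\la\Hm,e_i\ra$, the operators
\[
Y_i\coloneqq e_i-\tfrac12\la\Hm,e_i\ra
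\]
are skew-symmetric on $C_c^\infty(S)\subset L^2(S)$. Since $\Hm\perp[\sg,\sg]$, they satisfy $[Y_i,Y_j]=\sum_kc_{ijk}Y_k$. We set
\[
(\mathsf dh)_{ijk}=Y_ih_{jk}-Y_jh_{ik},\qquad(\delta h)_k=\sum_iY_ih_{ik}.
\]

\begin{proposition}\label{prop:squares}
For every compactly supported symmetric $2$-tensor $h$ on $S$,
\[
Q(h)=\frac12\big\|\mathsf dh+\Psi\big\|^2+\Big\|\delta h+\frac32v\Big\|^2+\frac14\int_S\Big(|\Hm|^2|h|^2-\E(h)\Big).
\]
\end{proposition}

\begin{proof}
Let $F_{i;kj}=\sum_l(Y_ih_{kl},h_{jl})$, which is skew in $k$ and $j$, and put
\[
F_1=\sum c_{ijk}F_{i;kj},\qquad F_2=\sum c_{jki}F_{i;kj},\qquad\|Yh\|^2=\sum_i\|Y_ih\|^2 .
\]
We have $\nabla_{e_i}h=Y_ih+\frac12\la\Hm,e_i\ra h+[\Gamma_i,h]$, and the middle term is $L^2$-orthogonal to the other two. Also $2\sum_i(Y_ih,[\Gamma_i,h])=4\sum\Gamma_{ijk}F_{i;kj}=4F_1-2F_2$. By Lemma \ref{lem:order0},
\begin{equation}\label{eq:Qexp}
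Q(h)=\|Yh\|^2+4F_1-2F_2+\frac12\|\Psi\|^2+\frac94\|v\|^2+\frac14\int_S\Big(|\Hm|^2|h|^2-\E(h)\Big).
\end{equation}

We now expand the two squares. Integration by parts gives
\begin{equation}\label{eq:weitz}
\frac12\|\mathsf dh\|^2+\|\delta h\|^2=\|Yh\|^2+\sum\big(h_{jk},[Y_i,Y_j]h_{ik}\big)=\|Yh\|^2-F_2 .
\end{equation}
Since $P_{ijk}=\sum_lh_{il}c_{ljk}$ and $h$ is symmetric, moving $Y_i$ to the second factor gives
\[
\sum(Y_ih_{jk},P_{ijk})=\sum(Y_ih_{jk},P_{ikj})=-(\delta h,v).
\]
Directly from the definitions,
\[
\sum(Y_ih_{jk},P_{jik})=\sum(Y_ih_{jk},O_{ijk})=-F_1,\qquad\sum(Y_ih_{jk},P_{jki})=F_2 .
\]
Therefore
\begin{equation}\label{eq:cross}
(\mathsf dh,\Psi)=2\sum(Y_ih_{jk},\Psi_{ijk})=4F_1-F_2-3(\delta h,v).
\end{equation}
By \eqref{eq:weitz} and \eqref{eq:cross}, the two squares in the statement add up to the first five terms on the right-hand side of \eqref{eq:Qexp}.
\end{proof}

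In view of \eqref{eq:LQ}, we attach to any metric Lie algebra $\sg$ of dimension $m$ the number
\begin{equation}\label{eq:gamma}
\gamma(\sg)\coloneqq\frac14\Big(|\Hm|^2-\max_{|h|=1}\E(h)\Big)+\frac12(\scal+m).
\end{equation}
It depends continuously on the structure constants, and $\gamma-\frac m2$ is homogeneous of degree two in them. Dropping the squares in Proposition \ref{prop:squares} yields the following.

\begin{corollary}\label{cor:gamma}
For every compactly supported $h$, and hence for every $h\in W^{1,2}$,
\[
Q(h)+\tfrac12(\scal+m)\|h\|^2\ge\gamma(\sg)\|h\|^2 .
\]
\end{corollary}

\section{Algebraic bounds for solvsolitons}\label{sec:bounds}

Throughout this section $\sg$ is a normalized solvsoliton algebra, and we use Notation \ref{not:basis}. The soliton equation determines only the difference $b_x-a_x$. The next proposition bounds the two terms separately.

\begin{proposition}\label{prop:schwarz}
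For every $x\in\mathcal X$,
\[
a_x+w_x\le2-d_x\qquad\text{and}\qquad b_x+w_x\le d_x .
\]
\end{proposition}

\begin{proof}
Write $d=d_x$, $w=w_x$, $\alpha=a_x+w$ and $\beta=b_x+w$. By \eqref{eq:basic},
\begin{equation}\label{eq:slack}
d-\beta=2-d-\alpha,
\end{equation}
so the two inequalities are equivalent. Let $\Mo_i$ be the eigenvalue of $\Mo_\sg$ on $e_i$, and let $J_{ij}=\la[e_i,e_j],x\ra$. We compare two tensors on $\sg$, both skew in $i$ and $k$:
\[
\nu_{ikl}=\big\la\big(\pi(A_x^t)\mu\big)(e_i,e_k),e_l\big\ra,\qquad\xi_{ikl}=\zeta_{ikl}-\zeta_{kil},\quad\text{where}\quad\zeta_{ikl}=\sum_jJ_{ij}c_{jlk}.
\]

\emph{The norm of $\nu$.} Since $\pi(A_x)\mu=0$, formula \eqref{eq:moment} gives
\[
|\nu|^2=\la\pi([A_x,A_x^t])\mu,\mu\ra=4\sum_{k,l}\la[x,e_k],e_l\ra^2(\Mo_l-\Mo_k).
\]
In the nonzero terms, $\Mo_l-\Mo_k=d$ if $e_k\in\ngo$, while $e_l=x$ and $\Mo_l-\Mo_k=d-\frac12$ if $e_k\in\ag$. The corresponding coefficients add up to $a_x$ and to $w$. Thus
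\begin{equation}\label{eq:nu}
|\nu|^2=4d\alpha-2w .
\end{equation}

\emph{The norm of $\xi$.} We have $|\zeta|^2=\tr(\oa_\sg J^tJ)$. Let $G_{jlq}=\la[[e_j,e_l],e_q],x\ra$, so that $|G|^2=2\tr(\ob_\sg J^tJ)$. The Jacobi identity reads $G_{jlq}=G_{qlj}+G_{jql}$. Multiply it by $G_{jlq}$ and sum. The two terms on the right contribute equally, as one sees by interchanging $j$ and $l$. Hence
\[
\sum\zeta_{ikl}\zeta_{kil}=\sum G_{jlq}G_{qlj}=\tfrac12|G|^2=\tr(\ob_\sg J^tJ),
\]
and
\[
|\xi|^2=-4\tr(\Mo_\sg J^tJ)=-2\sum_{i,j}J_{ij}^2(\Mo_i+\Mo_j).
\]
In the nonzero terms, $\Mo_i+\Mo_j=d-2$ if $e_i,e_j\in\ngo$, and $\Mo_i+\Mo_j=d-\frac32$ otherwise. The corresponding coefficients $J_{ij}^2$ add up to $2b_x$ and to $2w$. Thus
\begin{equation}\label{eq:xi}
|\xi|^2=4(2-d)\beta-2w .
\end{equation}

\emph{The inner product.} For fixed $i$, the numbers $\nu_{ikl}$ are the entries of the endomorphism $\nu_i=[A_x^t,A_i]-\ad(A_x^te_i)$. We have
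\[
\tr(\nu_iA_j)=\tr\big(A_x^t[A_i,A_j]\big)-\Bk(A_x^te_i,e_j)=\alpha J_{ij}-\Bk(A_x^te_i,e_j).
\]
The last term vanishes unless $e_i=x$ and $e_j\in\ag$. In that case $\Bk(A_x^te_i,e_j)=J_{ij}=-\la\rho_x,e_j\ra$. Since $|J|^2=2\beta$,
\begin{equation}\label{eq:nuxi}
\la\nu,\xi\ra=2\sum_{i,j}J_{ij}\tr(\nu_iA_j)=4\alpha\beta-2w .
\end{equation}

Combining \eqref{eq:slack}--\eqref{eq:nuxi}, we find
\[
0\le|\nu-\xi|^2=4\alpha(d-\beta)+4\beta(2-d-\alpha)=4(\alpha+\beta)(2-d-\alpha).
\]
This proves the claim if $\alpha+\beta>0$. If $\alpha=\beta=0$, then $d=1$ and the claim is clear.
\end{proof}

The algebra $\ag'=\ag+\R D$ also satisfies the conditions of Definition \ref{def:norm}, and $\mathcal X$ is adapted to it. Let $w_x'$ be the analogue of $w_x$ for $\ag'\oplus\ngo$. Since $D/\sqrt T$ is a unit vector of $\ag'$, Proposition \ref{prop:schwarz} applied to $\ag'\oplus\ngo$ gives
\begin{equation}\label{eq:wprime}
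a_x\le2-d_x-w_x',\qquad b_x\le d_x-w_x',\qquad w_x'\ge\max\{w_x,\ d_x^2/T\}.
\end{equation}

\begin{corollary}\label{cor:bounds}
The eigenvalues of $D$ lie in $(0,2)$, the sectional curvature satisfies $|\sec|\le6$, and
\begin{equation}\label{eq:T}
T\ge\frac{2n+\max\{r,1\}}3\ge\frac m2 .
\end{equation}
\end{corollary}
\begin{proof}
The first claim follows from \eqref{eq:wprime}. Next, $\oa_\sg\le2\Id$, so $|[y,z]|$ and $|U(y,z)|$ are at most $\sqrt2$ for unit vectors $y,z$. The curvature bound then follows from \eqref{eq:sec}. Finally, summing the first inequality of \eqref{eq:wprime} over $\mathcal X$ and using \eqref{eq:basic} and \eqref{eq:traces}, we get $4(n-T)\le2n-T-\dim\ag'$. This proves \eqref{eq:T}, since $r\le n$.
\end{proof}

We can now estimate the error term \eqref{eq:E}.

\begin{proposition}\label{prop:E}
Let $\E_{\max}=\max_{|h|=1}\E(h)$. Then
\begin{enumerate}
\item $\E_{\max}\le\frac{11}3$;
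\item $\E_{\max}\le3+\frac T8$;
\item $\E_{\max}\le\max\big\{\frac73,\ \frac53+2(n-T)\big\}$;
\item $\E_{\max}\le1$ if $\ngo$ is abelian.
\end{enumerate}
\end{proposition}

\begin{proof}
On symmetric endomorphisms of $\sg$ consider the operator $\mathcal Ch=\frac12\sum_p[\ad Z_p,[\ad Z_p,h]]$. We split $\E=\E_1+\E_2$, where
\[
\E_1(h)=\la\mathcal Ch,h\ra+\sum_p\la\ad Z_p,h\ra^2+\sum_x\la A_x,h\ra^2,\qquad\E_2(h)=\sum_x\Big(|A_xh|^2-\tr(A_xhA_xh)\Big).
\]

We first claim that $\E_1(h)\le|h|^2$. The $\ad Z_p$ are orthonormal diagonal matrices. The eigenvalues of $\mathcal C$ are the numbers $\frac12\sum_p\big((\ad Z_p)_{ii}-(\ad Z_p)_{jj}\big)^2$, and they are at most $1$ by Bessel's inequality. The matrices $\ad Z_p$ lie in the kernel of $\mathcal C$. The matrices $S_x=\frac12(A_x+A_x^t)$ satisfy
\[
\mathcal CS_x=\tfrac12w_xS_x,\qquad|S_x|^2=\tfrac12(a_x+w_x).
\]
They are orthogonal to each other and to the $\ad Z_p$, because $\oa_\sg$ is diagonal and $\Bk(\ngo,\sg)=0$. So the $\ad Z_p$ and the nonzero $S_x$ are eigenvectors of $\E_1$, with eigenvalues $1$ and $\frac12(a_x+2w_x)$, and $\E_1$ agrees with $\mathcal C$ on their orthogonal complement. Adding the two inequalities of Proposition \ref{prop:schwarz} gives
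\begin{equation}\label{eq:abw}
a_x+b_x+2w_x\le2,
\end{equation}
and the claim follows.

Next, $|\tr(A_xhA_xh)|$ is bounded both by $|A_xh|^2$ and by $|hA_x|^2$. Hence, for any $\theta\in[0,1]$,
\[
\E_2(h)\le\tr\Big(h^2\sum_x\big((1+\theta)A_x^tA_x+(1-\theta)A_xA_x^t\big)\Big).
\]
The operator $\sum_xA_x^tA_x$ equals $\oa_\ngo$ on $\ngo$ and $\Id$ on $\ag$. The operator $\sum_xA_xA_x^t$ is diagonal, with eigenvalue $2b_y+w_y$ on $y\in\mathcal X$ and $0$ on $\ag$. Therefore
\begin{equation}\label{eq:theta}
\E_{\max}\le1+\max\Big\{1+\theta,\ \max_x\big((1+\theta)a_x+(1-\theta)(2b_x+w_x)\big)\Big\}.
\end{equation}

Take $\theta=0$. By \eqref{eq:wprime},
\[
a_x+2b_x+w_x\le2+d_x-2w_x'\le2+d_x-\frac{2d_x^2}T\le2+\frac T8,
\]
which proves (2).

Take $\theta=\frac13$. By \eqref{eq:abw}, $\frac43(a_x+b_x)+\frac23w_x\le\frac23+a_x+b_x$, so
\[
\E_{\max}\le\max\Big\{\frac73,\ \frac53+\max_x(a_x+b_x)\Big\}.
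\]
Together with \eqref{eq:abw} this proves (1). Since $D$ is positive, $x$ occurs at most once among the indices of a nonzero structure constant of $\ngo$. Thus $2a_x+2b_x\le|\mu_\ngo|^2=4(n-T)$, and (3) follows.

Finally, suppose that $\ngo$ is abelian. Then $A_x$ has rank at most one, so $\tr(A_xhA_xh)=\la A_x,h\ra^2$. Writing $\mathrm{pr}_\ag$ for the orthogonal projection to $\ag$, we get
\[
\E(h)=\la\mathcal Ch,h\ra+\sum_p\la\ad Z_p,h\ra^2+|\mathrm{pr}_\ag h|^2 .
\]
This form is block diagonal for the splitting $S^2\sg=S^2\ngo\oplus(\ag\otimes\ngo)\oplus S^2\ag$. On the first block it is at most $|h|^2$, as above. On the second its eigenvalues are $\frac12w_x+\frac12\le1$, and on the third it equals $|h|^2$. This proves (4).
\end{proof}

\section{The stability conjecture on solvsolitons}\label{sec:main}

\begin{theorem}\label{thm:gamma}
Let $\sg$ be a normalized solvsoliton algebra of dimension $m$. If $n=r=1$, then $\gamma(\sg)\ge0$. In all other cases $\gamma(\sg)\ge\kappa_m$.
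\end{theorem}

\begin{proof}
By \eqref{eq:gamma} and \eqref{eq:traces},
\[
4\gamma(\sg)=2T-|\Hm|^2-\E_{\max}\ge T-\E_{\max}.
\]
Proposition \ref{prop:E}(1) and \eqref{eq:T} give $\gamma(\sg)\ge\frac m8-\frac{11}{12}$. To obtain the lower bound $\frac1{20}$ we distinguish three cases.

Suppose that $\ngo$ is abelian. Then $T=n$, and $4\gamma(\sg)\ge2n-|\Hm|^2-1$ by Proposition \ref{prop:E}(4). This is at least $1$ if $n\ge2$ or $r=0$, and it is $0$ if $n=r=1$.

Suppose that $T\ge\frac{11}3$. By Proposition \ref{prop:E}(2),
\[
4\gamma(\sg)\ge\frac78T-3\ge\frac5{24}>\frac4{20}.
\]

Suppose that $\ngo$ is not abelian and $T<\frac{11}3$. Then $n\le4$ by \eqref{eq:T}. There are three nonabelian nilpotent Lie algebras of dimension at most four: the Heisenberg algebra $\mathfrak h_3$, the sum $\mathfrak h_3\oplus\R$, and the filiform algebra $\mathfrak l_4$. Their nilsoliton metrics are unique up to isometry and scaling \cite{Lau01}. In our normalization $D$ has the eigenvalues
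\[
\big(\tfrac23,\tfrac23,\tfrac43\big),\qquad\big(\tfrac23,\tfrac23,\tfrac43,1\big),\qquad\big(\tfrac13,\tfrac23,1,\tfrac43\big),
\]
respectively \cite{Lau02}. The second has $T=\frac{11}3$ and was covered above. By Proposition \ref{prop:E}(3), we have $T=\frac83$ and $\E_{\max}\le\frac73$ for $\mathfrak h_3$, and $T=\frac{10}3$ and $\E_{\max}\le3$ for $\mathfrak l_4$. In both cases $4\gamma(\sg)\ge\frac13$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By scaling we may assume that $\lambda=-1$. By Theorem \ref{thm:structure}, $M$ is a Lie group whose Lie algebra $\sg$ is a normalized solvsoliton algebra. Formula \eqref{eq:LQ} and Corollary \ref{cor:gamma} give $(Lh,h)\le-\gamma(\sg)\|h\|^2$. The result follows from Theorem \ref{thm:gamma}, since $n=r=1$ is the hyperbolic plane.
\end{proof}

\begin{remark}\label{rem:sharp}
On the hyperbolic plane, the real part $h_0$ of a square-integrable holomorphic quadratic differential satisfies $Lh_0=0$. So the exception in Theorem \ref{thm:A} is necessary. On a product of $q\ge2$ hyperbolic planes with $\lambda=-1$, consider $h=fh_0$, where $h_0$ lives on the first factor and $f$ is a function on the others. Then $Q(h)=\|h_0\|^2\|\nabla f\|^2$. The spectral gap is therefore at most $\frac{q-1}4=\frac m8-\frac14$, which exceeds $\kappa_m$ by at most $\frac23$.
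\end{remark}

\section{Inhomogeneous perturbations of left-invariant Ricci flows}\label{sec:dynamics}

Let $\bar g(t)$ be as in Theorem \ref{thm:B}, on the group $S$, and let
\[
\hat g(t)=(1+2t)^{-1}\bar g(t).
\]
Denote by $\gamma(t)$ the number \eqref{eq:gamma} for the metric $\hat g(t)$.

\begin{lemma}\label{lem:asymptotic}
The metrics $\hat g(t)$, $t\ge0$, have uniformly bounded geometry, and
\[
\liminf_{t\to\infty}\gamma(t)\ge\kappa_m .
\]
\end{lemma}

\begin{proof}
The Killing form of a completely solvable Lie algebra is positive semidefinite, so \eqref{eq:scal} gives $|\mu|^2\le-4\scal$. The inequality $\frac d{dt}\scal\ge\frac2m\scal^2$ implies $|\scal(\bar g(t))|\le C(1+2t)^{-1}$. Hence the structure constants $\mu(t)$ in a $\hat g(t)$-orthonormal basis are bounded. The exponential map of a simply connected, completely solvable group is a diffeomorphism, and in exponential coordinates the metric depends smoothly on the point and on the structure constants. This gives uniform bounds for the curvature, its derivatives and the injectivity radius.

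Let $t_j\to\infty$. After passing to a subsequence, $\mu(t_j)$ converges to a completely solvable bracket $\mu_\infty$. In exponential coordinates, $\hat g(t_j)$ converges smoothly on compact sets to the corresponding left-invariant metric $g_\infty$. If $g_\infty$ is flat, then $\mu_\infty=0$ and $\gamma(\mu_\infty)=\frac m2\ge\kappa_m$.

Otherwise, by \cite[Corollary 2]{BL18}, $g_\infty$ is an expanding soliton with some constant $\lambda<0$. The rescaled flows
\[
s\mapsto(1+2t_j)^{-1}\bar g\big(t_j+(1+2t_j)s\big)
\]
have curvature at most $C(1+2s)^{-1}$, so the Ricci flow through $g_\infty$ exists for all $s>-\frac12$. This flow is self-similar with scale factor $1-2\lambda s$, and therefore $|\lambda|\le1$. By Theorem \ref{thm:structure}, $|\lambda|g_\infty$ is isometric to a group whose Lie algebra $\sg'$ is a normalized solvsoliton algebra. Isometric simply connected, completely solvable groups have isometrically isomorphic Lie algebras \cite{Ale}, \cite{GW}. Since $\gamma-\frac m2$ is quadratic in the bracket and $m\ge3$, Theorem \ref{thm:gamma} gives
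\[
\gamma(\mu_\infty)=|\lambda|\,\gamma(\sg')+(1-|\lambda|)\tfrac m2\ge\kappa_m .
\]
The lemma follows from the continuity of $\gamma$.
\end{proof}

We recall some standard facts on the Ricci--DeTurck flow; see \cite{Shi}, \cite{Sim} and, for an evolving background, \cite[Appendix A]{BK}. Let $\tilde g(t)=\bar g(t)+k(t)$ be the Ricci--DeTurck flow with background $\bar g(t)$ and $k(0)=k_0$. With norms and derivatives taken with respect to $\bar g(t)$, we have, for $|k|\le\frac12$,
\begin{equation}\label{eq:deturck}
\partial_tk=\Delta_Lk+\nabla_a\big((\tilde g^{ab}-\bar g^{ab})\nabla_bk\big)+\mathcal R,\qquad|\mathcal R|\le C\big(|\nabla k|^2+|\Rm||k|^2\big).
\end{equation}
There is $\delta_0(m)>0$ such that the following statements hold as long as $\sup|k|\le\delta_0$. The solution can be continued, and all derivatives of $k$ are bounded on compact time intervals. The maximum principle, applied to $(\partial_t-\tilde g^{ab}\nabla_a\nabla_b)|k|^2\le C|\Rm||k|^2$, and the interior estimates give
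\begin{equation}\label{eq:apriori}
\sup|k(t)|\le(1+2t)^{C}\sup|k_0|,\qquad\sup|\nabla^lk(t)|\le C_l\,t^{-l/2}\quad(t\ge1).
\end{equation}
Here we used Lemma \ref{lem:asymptotic}, and the constants depend only on $\bar g$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\delta\le\delta_0$ be a small constant, to be chosen depending only on $\bar g$, and assume that $\epsilon<\delta$. Let $[0,t^*)$ be the maximal interval on which the solution exists with $\sup|k|\le\delta$.

We first check that $k(t)\in L^2$. Let $\varrho$ be the $\bar g(0)$-distance to the identity, and let $f_R=\exp(-N\max\{\varrho-R,0\})$, with $N$ so large that $f_R$ is integrable. On a compact time interval, \eqref{eq:deturck} and integration by parts give
\[
\frac d{dt}\int f_R|k|^2\le-\int f_R|\nabla k|^2+C\int f_R|k|^2,
\]
with $C$ independent of $R$. Letting $R\to\infty$, we find that $\|k(t)\|^2\le e^{Ct}K^2$, and that $\nabla k$ is square integrable in space and time. This justifies the integration by parts below.

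Put $\hat k=(1+2t)^{-1}k$. From now on, norms, derivatives and integrals of $\hat k$ refer to $\hat g(t)$. In particular $|\hat k|=|k|_{\bar g(t)}$. Let $E(t)=\|\hat k(t)\|^2$. When we differentiate $E$ using \eqref{eq:deturck}, the Ricci terms in $\Delta_L$ cancel against the variation of the pointwise norm. We obtain
\[
(1+2t)E'\le-2\Big(Q(\hat k)+\tfrac12\big(\scal(\hat g)+m\big)E\Big)+C\delta\big(\|\nabla\hat k\|^2+E\big).
\]
By Corollary \ref{cor:gamma}, the first bracket is at least $\gamma(t)E$. Since the curvature of $\hat g(t)$ is bounded, it is also at least $\|\nabla\hat k\|^2-CE$. We use a convex combination of these two estimates to absorb the last term. By Lemma \ref{lem:asymptotic}, we can choose $\delta$ and a time $t_1$, depending only on $\bar g$, such that
\[
(1+2t)E'\le-\tfrac32\kappa_mE\qquad\text{for }t_1\le t<t^* .
\]
Together with the bound on $[0,t_1]$, this gives
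\begin{equation}\label{eq:decay}
E(t)\le CK^2(1+2t)^{-\frac34\kappa_m}\qquad\text{for }0\le t<t^* .
\end{equation}

For $t\ge1$, \eqref{eq:apriori} bounds all derivatives of $\hat k$ uniformly. Since $\hat g(t)$ has uniformly bounded geometry, interpolation on balls of a fixed radius turns \eqref{eq:decay} into
\begin{equation}\label{eq:pointwise}
\sup|\nabla^l\hat k(t)|\le C_l(K)\,t^{-\kappa_m/4}\qquad\text{for }1\le t<t^* .
\end{equation}
These constants do not depend on $\epsilon$. Choose $t_2\ge1$ with $C_0(K)\,t_2^{-\kappa_m/4}\le\frac\delta2$. By the first estimate in \eqref{eq:apriori}, we can then choose $\epsilon$ so small that $\sup|k|\le\frac\delta2$ for $t\le t_2$. Thus $\sup|k|\le\frac\delta2$ on all of $[0,t^*)$, and so $t^*=\infty$.

The DeTurck vector field is bounded on compact time intervals, so it generates diffeomorphisms $\Phi_t$, with $\Phi_0=\Id$, such that $\tilde g(t)=\Phi_t^*g(t)$ for a complete Ricci flow $g(t)$. This flow has bounded curvature on compact time intervals, and by \cite{CZ} it is the only such flow starting at $\bar g(0)+k_0$. The estimate in the theorem is \eqref{eq:pointwise}, written with respect to $\bar g(t)$. The last statement follows from Theorem \ref{thm:structure}.
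\end{proof}

We conclude with a consequence for the Einstein equation.

\begin{corollary}
Let $(M^m,g)$, $m\ge3$, be a homogeneous Einstein manifold with $\ric(g)=-g$. Let $k_0$ satisfy the hypotheses of Theorem \ref{thm:B} for $\bar g(t)=(1+2t)g$. If $\ric(g+k_0)=-(g+k_0)$, then $g+k_0$ is isometric to $g$.
\end{corollary}
\begin{proof}
The Ricci flow starting at $g+k_0$ is $(1+2t)(g+k_0)$. By Theorem \ref{thm:B}, $\Phi_t^*(g+k_0)\to g$ uniformly. After composing $\Phi_t$ with isometries of $g$, we may assume that all $\Phi_t$ fix a given point. By the Arzel\`a--Ascoli theorem, they subconverge to an isometry.
\end{proof}

\end{document}
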